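# Smooth fit and optimal reflection for convex singular control in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study singular control of a Brownian motion with affine drift in $\mathbb R^d$ under a uniformly convex running cost. The gradient constraint may be any polyhedron, any smooth convex body or, more generally, any cone reducible set. We prove that the value function is $C^2$ everywhere, including at corners of the free boundary, and that the optimal process is a continuous reflected diffusion. For the Euclidean constraint and smooth running cost the free boundary is $C^\infty$, which extends the planar theorem of Soner and Shreve to all dimensions. For the ergodic problem we prove that the eigenfunction is unique, and that optimal relaxed stationary controls and mean field equilibria are realised by strict reflecting controls.

## 1. Introduction

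### 1.1 The problem

Let $K\subset\mathbb R^d$ be closed and convex, with $0\in\operatorname{int}K$. Write $|p|_K$ for its gauge, and set
$$h(v)=\sup_{p\in K}p\cdot v,\qquad N(p)=\{v:\ p\cdot v=h(v)\}\quad(p\in K).$$
Thus $N(p)$ is the outer normal cone and $h(v)\ge c|v|$. Directions with $h(v)=\infty$ are forbidden to the controller.

A control is an adapted càdlàg process $\xi$ of locally bounded variation with $\xi_{0-}=0$. For $\delta>0$, the state, cost and value are
$$X_t=x+\int_0^t\beta(X_s)\,ds+\sqrt2\,W_t-\xi_t,$$
$$J(x,\xi)=E\int_{[0,\infty)}e^{-\delta t}\big(f(X_t)\,dt+h(d\xi_t)\big),\qquad u(x)=\inf_\xi J(x,\xi).$$
Here $h(d\xi)=h(d\xi/d|\xi|)\,d|\xi|$. Throughout we assume
$$\beta(x)=b+Ax,\quad \sup_{t\ge0}|e^{tA}|<\infty,\qquad f\in C^{1,1},\quad \kappa I\le D^2f\le LI,\quad\kappa>0. \tag{H}$$
Any constant nondegenerate covariance reduces to this case by a linear change of variables. With $\mathcal L=\Delta+\beta\cdot D$, the Bellman equation is
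$$\max\{\delta u-\mathcal Lu-f,\ |Du|_K-1\}=0. \tag{1.1}$$
The no-action region is $\Omega=\{Du\in\operatorname{int}K\}$.

Two basic questions are whether $u\in C^2$ (the principle of smooth fit), and whether the optimal control is reflection at $\partial\Omega$.

### 1.2 Previous results

Cohen and Sun [CS], building on [KS], prove existence of optimal stationary singular controls and of mean field equilibria for general multidimensional dynamics. Their controls are relaxed rather than strict, and they leave the link with long-run average costs for future work. For convex problems, the best results known to me are the following.

- **General regularity.** Solutions are $C^{1,1}$ in many settings. See Evans [E], Wiegner [W], Hynd [H1, H2] and, for the polyhedral ergodic problem arising from transaction costs, Possamaï, Soner and Touzi [PST].
- **The ball.** Soner and Shreve [SS1] answered both questions for $d=2$ and proved regularity of $\partial\Omega$. In higher dimensions smooth fit is known for radial data [DZ, K2, H1].
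- **Coordinate directions.** Shreve and Soner [SS2] treat one control direction. Williams, Chow and Menaldi [WCM] obtain free boundary regularity away from corners. For a portfolio equation with a box constraint and a different operator, Chen and Qian [CQ] recently proved $C^{2,\alpha}$ regularity away from corners, and at corners when $d=2$. Corners in higher dimensions are not covered there.
- **The optimal process.** For the ball in any dimension, Kruk [K1] shows that it solves a *modified* Skorokhod problem, which permits jumps along segments of $\partial\Omega$. Dianetti and Ferrari [DF] obtain this description for more general dynamics with one controlled coordinate.
- **The ergodic problem.** The eigenvalue is unique [H1]. Uniqueness of the eigenfunction is stated as unknown in [H2].

### 1.3 Results

We borrow a notion from optimization [BS]. Call $K$ **cone reducible** if each $p\in\partial K$ has a neighbourhood $U$, a $C^4$ submersion $G:U\to\mathbb R^\ell$ with $G(p)=0$, and a closed convex cone $\mathcal C\subset\mathbb R^\ell$ containing no line, such that $K\cap U=G^{-1}(\mathcal C)$.

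Every polyhedron qualifies: project along the lineality space of the tangent cone. So do convex sets with $C^4$ boundary, their transversal intersections, and products of these examples.

**Theorem 1 (smooth fit).** *Let $K$ be cone reducible. Then $u\in C^2(\mathbb R^d)$ and $u$ solves (1.1) classically. The map $Du:\overline\Omega\to K$ is a homeomorphism. Writing $p\mapsto x_p$ for its inverse,*
$$\{Du=p\}=x_p+N(p),\qquad \{\delta u-\mathcal Lu=f\}=\overline\Omega .$$

**Theorem 2 (reflection).** *Let $K$ be cone reducible. The optimal process from $x$ has $X_0=x_{Du(x)}$, is continuous on $[0,\infty)$, and solves the Skorokhod problem*
$$X_t\in\overline\Omega,\qquad \frac{d\xi_t}{d|\xi|_t}\in N(Du(X_t))\quad d|\xi|\text{-a.e.} \tag{1.2}$$
*It is adapted to $W$. On any filtered space on which $W$ is a Brownian motion, it is the only controlled process with these properties.*

**Theorem 3 (free boundary).** *Assume also that $f\in C^\infty$. Suppose that near $p_0\in\partial K$ the boundary $\partial K$ is either flat, or $C^\infty$ with positive principal curvatures. Then, near $x_{p_0}$:*

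- *$\partial\Omega$ is a $C^\infty$ hypersurface, transversal to the direction of reflection;*
- *$u$ is $C^\infty$ up to $\partial\Omega$ from each side;*
- *$u$ is $C^{2,1}$ but not $C^3$.*

The ergodic Bellman equation is
$$\max\{\lambda-\mathcal Lu-f,\ |Du|_K-1\}=0,\qquad \lim_{|x|\to\infty}u(x)/h(x)=1. \tag{1.3}$$
We use the relaxation of [KS, CS], recording each action by its position $x$, direction $e$ and jump length $r$. A *relaxed stationary control* is a probability measure $m$ on $\mathbb R^d$ and a finite measure $\mu$ on $\mathbb R^d\times S^{d-1}\times[0,\infty)$ such that
$$\int\mathcal L\varphi\,dm=\int\!\!\int_0^1 e\cdot D\varphi(x-sre)\,ds\,\mu(dx,de,dr),\qquad\varphi\in C_c^2. \tag{1.4}$$
Its cost is $\int f\,dm+\int h(e)\,d\mu$.

**Theorem 4 (ergodic control).** *Let $K$ be bounded and cone reducible.*

*(a) Problem (1.3) has a continuous viscosity solution for exactly one $\lambda$, and that solution is unique up to an additive constant. It is convex, and the conclusions of Theorem 1 and, under its extra hypotheses, of Theorem 3 hold with $\lambda$ in place of $\delta u$. The associated problem (1.2) has a pathwise unique continuous strong solution.*

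*(b) From every initial state, this reflected process minimises*
$$\limsup_{t\to\infty}\frac1t\,E\int_{[0,t]}\big(f(X_s)\,ds+h(d\xi_s)\big).$$
*The minimum is $\lambda$. The process has a unique invariant law $m^*$.*

*(c) The least cost of a relaxed stationary control is $\lambda$, and the stationary reflected process attains it. Every minimiser has $m=m^*$, and its $\mu$ is concentrated on $\{x\in\partial\Omega,\ e\in N(Du(x)),\ r=0\}$.*

Corollary 7.1 treats mean field games. Example 5.2 shows that Theorems 1 and 2 fail for general convex $K$. We do not treat state constraints, or the nonconvex and variable-coefficient models allowed in [CS].

**Method.** We first show that $D^2u$ is bounded above, as a matrix, by a continuous average along the optimal process, and that the two traces almost agree. This gives continuity of $D^2u$ wherever the optimal control does not jump (Section 3). We then show that the process $Du(X_t)$, which is confined to $K$, has very little normal volatility when it starts on $\partial K$. This determines the Hessian at all other points (Section 4). Neither step uses any regularity of $\partial\Omega$.

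## 2. Preliminaries

In Sections 2 and 3, $K$ need not be cone reducible. The methods of this section are standard; compare [MT, CH]. We work on Wiener space with the completed filtration and put $\|X\|^2=E\int_0^\infty e^{-\delta t}|X_t|^2dt$.

**Lemma 2.1.** *(a) Each $x$ has a unique optimal control $\xi^x$, with state $X^x$.*

*(b) $u$ is convex, $Du$ is Lipschitz with values in $K$, and*
$$Du(x)=E\int_0^\infty e^{t(A^T-\delta)}Df(X^x_t)\,dt .$$

*(c) $\|X^x-X^{x'}\|^2\le C\,(Du(x)-Du(x'))\cdot(x-x')$.*

*(d) For $t\ge0$ and every control,*
$$u(x)\le E\Big[\int_{[0,t]}e^{-\delta s}\big(f(X_s)ds+h(d\xi_s)\big)+e^{-\delta t}u(X_t)\Big],$$
*with equality for $\xi^x$. Given $\mathcal F_t$, the control $\xi^x_{t+\cdot}-\xi^x_t$ is optimal from $X^x_t$.*

*Proof.* The zero control gives $u(x)\le C(1+|x|^2)$. Since the dynamics are affine,
$$J(x,\xi)+J(x',\xi')\ge 2J\Big(\frac{x+x'}2,\frac{\xi+\xi'}2\Big)+\frac\kappa4\|X-X'\|^2. \tag{2.1}$$
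Hence $u$ is convex and minimising states form a Cauchy sequence. Along a subsequence, the states and controls converge almost surely in $L^1_{\rm loc}(dt)$.

Extend controls by zero to negative times. Then
$$\int e^{-\delta t}h(d\xi_t)=\sup\Big\{-\int\xi_t\cdot(e^{-\delta t}q_t)'\,dt:\ q\in C^1_c(\mathbb R;K)\Big\}.$$
The right side is lower semicontinuous in $L^1_{\rm loc}$, and its finiteness implies locally bounded variation. By Fatou's lemma, the right-continuous version of the limit is an optimal control. Uniqueness follows from (2.1).

Using $\xi^x$ from $x+z$ shifts the state by $e^{tA}z$. So
$$u(x+z)\le J(x+z,\xi^x)\le u(x)+p\cdot z+C|z|^2,$$
where $p$ is the expectation in (b). Together with convexity, this shows that $Du(x)=p$ and that $Du$ is Lipschitz. An initial jump gives $u(x+v)\le u(x)+h(v)$, so $Du\in K$. Part (c) follows from (2.1) and the supporting planes of $u$ at $x$ and $x'$.

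The last display also shows that $\xi^y$ is $C|z|^2$-optimal from $y+z$. Continue any control after time $t$ by $\xi^y$, where $y$ is the nearest point to $X_t$ in a fine grid. This proves the inequality in (d). Conversely, fixing the Brownian path up to time $t$ shows that the conditional remaining cost of any control is at least $u(X_t)$. For $\xi^x$, equality must therefore hold almost surely. ∎

Let $M(x)$ be the derivative of $Du$ where it exists, and $0$ elsewhere. It is bounded, symmetric and nonnegative. Put
$$F=f+\beta\cdot Du-\delta u,\qquad g=\operatorname{tr}M+F.$$
The function $F$ is continuous. Taking $\xi=0$ and $t\downarrow0$ in (d), Taylor's formula gives
$$g\ge0\quad\text{wherever $Du$ is differentiable.} \tag{2.2}$$

**Lemma 2.2.** *Let $X=X^x$. The process $Y_t=Du(X_t)$ is continuous, $Y_0=Du(x)$, and*
$$dY=\big(\delta Y-A^TY-Df(X)\big)dt+\sqrt2\,Z\,dW \tag{2.3}$$
*for a matrix process $Z$. For two initial points $x,x'$,*
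$$E\int_0^1\big(|X-X'|^2+|Y-Y'|^2+|Z-Z'|^2\big)dt\le C|x-x'|^2. \tag{2.4}$$

*Proof.* Let $\Xi_t=\int_0^te^{s(A^T-\delta)}Df(X_s)ds$. By Lemma 2.1(b) and (d),
$$e^{t(A^T-\delta)}Y_t+\Xi_t=E[\Xi_\infty\mid\mathcal F_t].$$
The left side is right-continuous, so martingale representation gives continuity and (2.3). By (c), $E\sup_t|\Xi_t-\Xi'_t|^2\le C|x-x'|^2$. The Itô isometry now gives (2.4). ∎

For $v\in C^2$ we write Itô's formula as
$$v(X_t)=v(x)+\int_0^t\mathcal Lv(X_s)\,ds+\sqrt2\int_0^tDv(X_s)\cdot dW_s-\int_{[0,t]}\overline{Dv}_s\cdot d\xi_s. \tag{2.5}$$
Here $\overline{Dv}_s$ is the average of $Dv$ over the segment $[X_{s-},X_s]$, and $X_{0-}=x$. The next lemma is an elementary form of Krylov's occupation estimate.

**Lemma 2.3.** *For Borel sets $B$,*
$$E\int_0^t1_B(X^x_s)\,ds\le C_t(1+|x|^2)\,|B|^{1/d}.$$
*For bounded Borel $\psi$, the function $x\mapsto E\int_0^t\psi(X^x_s)ds$ is continuous.*

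*Proof.* Let $\psi\in C_c^\infty$ with $0\le\psi\le1$, and let $v$ be its Newtonian potential, so that $\Delta v=\psi$. Then
$$|Dv(y)|\le C\int|y-z|^{1-d}\psi(z)\,dz\le C\|\psi\|_{L^1}^{1/d}.$$
By (2.5),
$$E\int_0^t\psi(X_s)ds\le\|Dv\|_\infty\,E\Big[|X_t-x|+\int_0^t|\beta(X_s)|ds+|\xi|_t\Big].$$
The last expectation is at most $C_t(1+|x|^2)$, by the bound on $u$. The estimate extends to open sets by monotone convergence, and then to Borel sets by outer regularity.

The continuity statement holds for bounded continuous $\psi$ by Lemma 2.1(c). The general case follows from the estimate and Lusin's theorem. ∎

**Lemma 2.4.** *Almost surely, $g(X^x_t)=0$ for a.e. $t$, and $d\xi^x_t/d|\xi^x|_t\in N(Y_t)$ for $d|\xi^x|$-a.e. $t$.*

*Proof.* Mollification and Lemma 2.3 extend (2.5) to $v=u$ along $X^x$. The level sets of $Du$ are convex and $Du(X_{s-})=Du(X_s)$, so $\overline{Du}_s=Y_s$. Comparing with the equality in Lemma 2.1(d) gives
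$$E\int_{[0,t]}e^{-\delta s}\Big(g(X_s)\,ds+\big[h(d\xi_s)-Y_s\cdot d\xi_s\big]\Big)=0.$$
Both terms are nonnegative, by (2.2), Lemma 2.3 and $Y\in K$. ∎

The variable $\pi(x):=X_0^x$ is deterministic. Let
$$T=\{x:\pi(x)=x\}$$
be the set of points from which the optimal control has no initial jump. By Lemmas 2.2 and 2.4,
$$Du(\pi(x))=Du(x),\qquad x-\pi(x)\in N(Du(x)).$$
In particular $\Omega\subset T$.

By Lemma 2.1(c), $\pi$ is constant on each level set of $Du$. So each nonempty level set $\{Du=p\}$ contains exactly one point $x_p$ of $T$, and
$$\{Du=p\}=x_p+N(p). \tag{2.6}$$
For the inclusion $\supset$, note that $u(x_p+n)\le u(x_p)+p\cdot n$ when $n\in N(p)$, so $x_p+n$ minimises $u(x)-p\cdot x$.

Finally, Lemma 2.1(d) shows that $X^x_t\in T$ almost surely for each $t$.

## 3. Smooth fit on $T$

We call $Du$ *strictly differentiable* at $x_0$ if
$$Du(x')-Du(x)=M(x_0)(x'-x)+o(|x'-x|)\quad\text{as }x,x'\to x_0.$$
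In that case $M(x)\to M(x_0)$ as $x\to x_0$ through points of differentiability.

**Proposition 3.1.** *At every $x_0\in T$, $Du$ is strictly differentiable and $g(x_0)=0$.*

*Proof.* For $0<t\le1$ let
$$\overline M_t(x)=\frac1t\,E\int_0^tM(X^x_s)\,ds .$$
By Lemma 2.3 this is continuous in $x$. Use the control $\xi^x$ from $x\pm z$ in Lemma 2.1(d). With $z_s=e^{sA}z$,
$$u(x+z)+u(x-z)-2u(x)\le Cs|z|^2+E\big[u(X^x_s+z_s)+u(X^x_s-z_s)-2u(X^x_s)\big].$$
Average over $s\in(0,t)$, divide by $|z|^2$, and let $z\to0$ along a fixed direction. Lemma 2.3 and dominated convergence give, at each point of differentiability of $Du$,
$$M(x)\le\overline M_t(x)+Ct\,I. \tag{3.1}$$
By (2.2), the nonnegative matrix $\overline M_t(x)+CtI-M(x)$ has trace at most
$$\varepsilon_t(x):=\operatorname{tr}\overline M_t(x)+F(x)+Cdt .$$
Its norm is at most its trace. Since $\overline M_t$ and $\varepsilon_t$ are continuous,
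$$\operatorname*{ess\,limsup}_{x\to x_0}|M(x)-\overline M_t(x_0)|\le\varepsilon_t(x_0)+Ct .$$

By Lemma 2.4, $\operatorname{tr}M(X_s^{x_0})=-F(X_s^{x_0})$ for a.e. $s$. These quantities are bounded. Also $X_s^{x_0}\to x_0$ as $s\downarrow0$, because $x_0\in T$. Hence $\varepsilon_t(x_0)\to0$ as $t\downarrow0$.

It follows that $M$ has an essential limit $M_0$ at $x_0$, of trace $-F(x_0)$. The Lipschitz constant of $Du(x)-M_0x$ on $B_r(x_0)$ therefore tends to zero with $r$. ∎

For $x\in T$ and $p=Du(x)$, the identity $g(x)=0$ and convexity give
$$f(x)+\operatorname{tr}M(x)\le\delta u(0)+\delta p\cdot x-\beta(x)\cdot p. \tag{3.2}$$
Consequently
$$|x|\le C(1+|Du(x)|)\ \text{ on }T,\qquad |X_t|\le C(1+|Y_t|)\ \text{ for all }t. \tag{3.3}$$

**Lemma 3.2.** *The map $Du:T\to K$ is a bijection. If $T$ is closed, it is a homeomorphism and $T=\overline\Omega$.*

*Proof.* The range $R=Du(\mathbb R^d)=Du(T)$ is closed, by (3.3). Since $u$ is bounded below, $\inf|Du|=0$, so $0\in R$.

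The map $Du$ is injective on the open set $\Omega$. By invariance of domain, $R\cap\operatorname{int}K=Du(\Omega)$ is open. Connectedness gives $R\supset\operatorname{int}K$, so $R=K$.

If $T$ is closed, the bijection is proper by (3.3), hence a homeomorphism. Then $\Omega$ is dense in $T$, because $\operatorname{int}K$ is dense in $K$. ∎

**Lemma 3.3.** *In (2.3), $Z_t=M(X_t)$ for $dt\otimes P$-almost every point.*

*Proof.* For a.e. $t$, the path $\xi$ is almost surely differentiable at $t$, and $\varepsilon^{-1}E\int_t^{t+\varepsilon}|Z_s-Z_t|^2ds\to0$. Fix such a $t$ and put $\gamma_\varepsilon=(W_{t+\varepsilon}-W_t)/\sqrt\varepsilon$.

Up to errors tending to zero in probability, $(Y_{t+\varepsilon}-Y_t)/\sqrt{2\varepsilon}$ equals $Z_t\gamma_\varepsilon$ by (2.3), and equals $M(X_t)\gamma_\varepsilon$ by Proposition 3.1. Since $\gamma_\varepsilon$ is standard Gaussian and independent of $\mathcal F_t$, the two matrices agree. ∎

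## 4. Smooth fit at all other points

From now on $K$ is cone reducible. Fix $p\in\partial K$ and its reduction $(U,G,\mathcal C)$. The dual cone of $\mathcal C$ has nonempty interior, so after a linear change in $\mathbb R^\ell$ we may assume $\mathcal C\subset[0,\infty)^\ell$.

Let $\Pi(q)$ be the orthogonal projection onto $\ker DG(q)$, multiplied by a smooth cutoff that is compactly supported in $U$ and equals $1$ near $p$. Thus $\Pi\in C^3_c$. For $q\in K\cap U$, the level manifold of $G$ through $q$ lies in $K$. Therefore
$$\Pi(q)N(q)=\{0\}\qquad\text{for all }q\in K. \tag{4.1}$$

Write $M_p=M(x_p)$. Each function $G_j(Du)$ has a local minimum at $x_p$, so $DG(p)M_p=0$. Hence
$$M_p=\Pi(p)M_p=M_p\Pi(p). \tag{4.2}$$

Fix $n\in N(p)$ and define a linear map $S$ by $S\eta=-D\Pi(p)[\eta]\,n$. We claim that $I+M_pS$ is invertible.

For $\eta\in\ker DG(p)$, take a curve $q(s)$ in $\{G=0\}\subset K$ with $q(0)=p$ and $q'(0)=\eta$. Differentiating $q'=\Pi(q)q'$ gives $\eta\cdot S\eta=-n\cdot q''(0)$. This is nonnegative because $n\cdot q(s)$ is maximal at $s=0$.

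Now suppose $\eta=-M_pS\eta$. Then $\eta\in\ker DG(p)$, and
$$0\le\eta\cdot S\eta=-S\eta\cdot M_pS\eta\le0.$$
Thus $M_pS\eta=0$ and $\eta=0$, which proves the claim.

**Lemma 4.1.** *Let $X=X^{x_p}$ and $\sigma_s=|M(X_s)(I-\Pi(Y_s))|$. Then $t^{-2}\int_0^t\sigma_s^2\,ds$ is bounded in probability as $t\downarrow0$.*

*Proof.* Let $\tau>0$ be the exit time of $Y$ from a small ball around $p$ on which the cutoff equals $1$. The process $G_j(Y_{s\wedge\tau})$ is nonnegative and starts at $0$. By (2.3), (3.3) and Lemma 3.3, its drift is bounded by a constant $C_0$. So its martingale part $\mathcal N^j$ is at least $-C_0t$ on $[0,t]$.

Representing $\mathcal N^j$ as a time-changed Brownian motion $\widetilde W$,
$$P\big(\langle\mathcal N^j\rangle_t>Rt^2\big)\le P\Big(\min_{[0,Rt^2]}\widetilde W\ge-C_0t\Big)\le \frac{C_0}{\sqrt R}.$$
Here $\langle\mathcal N^j\rangle_t=2\int_0^{t\wedge\tau}|M(X_s)DG_j(Y_s)|^2ds$.

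Before $\tau$, the vectors $DG_j(Y_s)$ are uniformly linearly independent and span the range of $I-\Pi(Y_s)$. So $\sigma_s^2\le C\sum_j|M(X_s)DG_j(Y_s)|^2$. Finally $P(\tau\le t)\to0$. ∎

**Proposition 4.2.** *$Du$ is strictly differentiable at $x_0=x_p+n$, with derivative $(I+M_pS)^{-1}M_p$.*

*Proof.* Let $x_k,x_k'\to x_0$ with $r_k=|x'_k-x_k|>0$, and suppose that
$$\frac{x_k'-x_k}{r_k}\to z,\qquad\frac{Du(x_k')-Du(x_k)}{r_k}\to\eta_* .$$
Since $Du$ is Lipschitz, it suffices to prove that $(I+M_pS)\eta_*=M_pz$ for every such sequence.

*Step 1: a quantity on which the control does not act.* Put
$$\Theta(x)=\Pi(Du(x))\,(x-x_p).$$
Along any optimal process, $\Theta(X)=\Pi(Y)(X-x_p)$. The process $\Pi(Y)$ is a continuous Itô process. By (4.1) and Lemma 2.4, $\Pi(Y)\,d\xi=0$, including at time $0$. The product rule therefore gives
$$\Theta(X_t)=\Theta(x)+\int_0^t\Gamma(X,Y,Z)\,ds+\int_0^t\Sigma(X,Y,Z)\,dW. \tag{4.3}$$
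The functions $\Gamma,\Sigma$ are locally Lipschitz and vanish when $Y\notin\operatorname{supp}\Pi$. When $Y\in\operatorname{supp}\Pi$, both $X$ and $Z$ are bounded, by (3.3) and Lemma 3.3. After a cutoff we may thus take $\Gamma,\Sigma$ globally Lipschitz.

*Step 2: linearisation.* Let $\zeta^k,\eta^k,\theta^k$ be the differences of $X$, $Y$ and $\Theta(X)$ between the optimal processes from $x_k'$ and from $x_k$, divided by $r_k$. Then $\eta^k_0\to\eta_*$ and
$$\theta^k_0\to\theta_*:=\Pi(p)z-S\eta_* .$$
By (2.3), (2.4) and (4.3), for $s\le1$,
$$E\int_0^1|\zeta^k_t|^2dt\le C,\qquad E|\eta_s^k|^2+E|\theta^k_s|^2\le C,$$
$$|E\eta^k_s-\eta^k_0|+|E\theta^k_s-\theta^k_0|\le C\sqrt s .$$
Pass to weak limits $\zeta,\eta,\theta$ in $L^2(ds\otimes P)$ on $[0,1]$. For a.e. $s$,
$$E|\eta_s|^2+E|\theta_s|^2\le C,\qquad|E\eta_s-\eta_*|+|E\theta_s-\theta_*|\le C\sqrt s. \tag{4.4}$$

Both optimal states converge strongly in $L^2$ to $X=X^{x_0}=X^{x_p}$, which lies in $T$ almost everywhere. By Proposition 3.1,
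$$|\eta^k-M(X)\zeta^k|\le\varepsilon^k|\zeta^k|,$$
where $\varepsilon^k$ is uniformly bounded and tends to $0$ in measure. The right side tends to $0$ in $L^1$, so
$$\eta=M(X)\zeta. \tag{4.5}$$
By the mean value formula for $\Pi$, the process $\theta^k$ is linear in $(\zeta^k,\eta^k)$, with coefficients that converge strongly in $L^2$. In the limit,
$$\theta=\Pi(Y)\zeta+D\Pi(Y)[\eta]\,(X-x_p). \tag{4.6}$$

*Step 3: the limit $t\downarrow0$.* Let
$$D_t=\frac1t\int_0^t(\eta_s-M_p\theta_s)\,ds.$$
By (4.4), $D_t$ is bounded in $L^2(P)$ and $ED_t\to\eta_*-M_p\theta_*$. By (4.5) and (4.6),
$$\eta-M_p\theta=(M(X)-M_p)\theta-M(X)D\Pi(Y)[\eta](X-x_p)+M(X)(I-\Pi(Y))\zeta .$$
Put $\omega_t=\operatorname*{ess\,sup}_{s\le t}\big(|M(X_s)-M_p|+|X_s-x_p|\big)$. By Proposition 3.1, $\omega_t\to0$ almost surely. The Cauchy–Schwarz inequality gives
$$|D_t|\le\frac{C\omega_t}t\int_0^t(|\theta_s|+|\eta_s|)\,ds+\Big(\frac1{t^2}\int_0^t\sigma_s^2ds\Big)^{1/2}\Big(\int_0^t|\zeta_s|^2ds\Big)^{1/2}.$$
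The first term tends to $0$ in probability by (4.4). So does the second, by Lemma 4.1 and because $\zeta\in L^2$.

Uniform integrability gives $ED_t\to0$. Hence $\eta_*=M_p\theta_*$, which by (4.2) equals $M_pz-M_pS\eta_*$. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** By (2.6) and Propositions 3.1 and 4.2, $Du$ is strictly differentiable everywhere. Thus $u\in C^2$, and $g$ is continuous and nonnegative.

We show that $T=\{g=0\}$. Let $x\ne x'$ lie in $\{Du=p\}$, with midpoint $\bar x$. The convex function $v(y)=u(y)-u(x_p)-p\cdot(y-x_p)$ vanishes to first order at all three points, and
$$2v(\bar x+z)\le v(x+z)+v(x'+z).$$
Hence $2M(\bar x)\le M(x)+M(x')$. On $\{Du=p\}$ the function $F-f$ is affine, so strict convexity of $f$ gives
$$0\le2g(\bar x)<g(x)+g(x').$$
Thus $g$ has at most one zero in $\{Du=p\}$, and this zero is $x_p$.

So $T=\{g=0\}$ is closed. Lemma 3.2 and (2.6) finish the proof. ∎

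**Lemma 5.1 (verification).** *Let $v\in C^2$ be bounded below, with bounded Hessian, $Dv\in K$, and $g_v:=\mathcal Lv-\delta v+f\ge0$. On any filtered space, $J(x,\xi)\ge v(x)$. Equality holds if $g_v(X_t)=0$ for a.e. $t$ and $\overline{Dv}\cdot d\xi=h(d\xi)$.*

*Proof.* Use the discounted form of (2.5). If $J<\infty$, then $\|X\|<\infty$. So the stochastic integral is a martingale, and $e^{-\delta t}Ev(X_t)\to0$ along a sequence. Since $\overline{Dv}\in K$, this gives $J\ge v(x)$. Under the equality conditions, localisation and the lower bound on $v$ give $J\le v(x)$. ∎

**Proof of Theorem 2.** Since $T=\overline\Omega$ is closed, $X_t\in\overline\Omega$ for all $t$. Thus $X_t=x_{Y_t}$, which is continuous by Lemma 2.2 and Theorem 1. Lemma 2.4 gives (1.2).

By Lemma 5.1, any other solution has cost $u(x)$, and its average with $\xi^x$ has cost at least $u(x)$. By (2.1) the two solutions coincide. ∎

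**Example 5.2.** Let $d=2$, $\beta=0$ and $f=|x|^2$. Let $K$ be compact, with corners dense in $\partial K$. We show that $T$ is not closed. Then Theorem 2 fails, and $u\notin C^2$ by the proof of Theorem 1.

Suppose $T$ is closed. By Section 3, $T=\overline\Omega$ is compact, and both $M|_T$ and $p\mapsto x_p$ are continuous. For $n\in N(p)$ the function $n\cdot Du$ is maximal at $x_p$, so $M(x_p)n=0$. Hence $M(x_p)=0$ for every corner $p$, and by density $M=0$ on $\partial\Omega$.

In $\Omega$ we have $\Delta M-\delta M=-2I$. The maximum principle gives $M=\phi I$ with $\phi>0$ in $\Omega$. A Hessian of this form is locally constant, which contradicts $\phi=0$ on $\partial\Omega$.

**Remark 5.3.** Let $K$ be bounded. The control that returns the state to $0$ whenever $|X|=1$ has finite cost, and shows that
$$\delta u(0)\le C\qquad\text{uniformly in }\delta\in(0,1]. \tag{5.1}$$
In Theorems 1–3 the upper bound on $D^2f$ is then needed only locally.

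To see this, write $f=f_0+\frac\kappa4|x|^2$ and replace $f_0$ by $\inf_y\{f_0(y)+R|x-y|\}$. The resulting cost $f_R\le f$ satisfies (H), and equals $f$ on any given ball once $R$ is large. By (3.2), its optimal processes stay in a ball independent of $R$. For large $R$ they are therefore optimal for $f$, with the same value.

## 6. The free boundary

The use of an obstacle problem for the constraint, and of the flow in the direction of control, goes back to [SS1]. We quote three results on nonnegative solutions of $\Delta w=q\,1_{\{w>0\}}$.

- **(O1)** An entire solution with bounded Hessian and constant $q>0$ is convex [C2; PSU, Ch. 5].
- **(O2)** Let $q>0$ be Hölder continuous, and let $x_0$ be a free boundary point. If $\{w=0\}$ contains a truncated open cone with vertex $x_0$, then the free boundary is $C^{1,\alpha}$ near $x_0$ for some $\alpha>0$ [C1, B, FGS].
- **(O3)** If moreover $w$ is $C^2$ up to the free boundary and $q\in C^{j,\alpha}$ with $j\ge1$, then the free boundary is $C^{j+1,\alpha}$ [KN].

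**Proof of Theorem 3.** Near $p_0$ write $K=\{H\le0\}$, where $H$ is smooth, $DH\neq0$, and either $D^2H\equiv0$ or $D^2H>0$. We work in a small ball around $x_0=x_{p_0}$, shrinking it as needed. Put
$$w=-H(Du),\quad\nu=DH(Du),\quad P=D^2H(Du),\quad\rho=\operatorname{dist}(\cdot,\Omega^c),$$
and let $\phi$ be the smallest eigenvalue of $M$.

The function $w$ is $C^1$ and nonnegative, and $\Omega=\{w>0\}$. So $Dw=0$ off $\Omega$. Also
$$Dw=-M\nu,\qquad 0\le\phi|\nu|^2\le-\nu\cdot Dw. \tag{6.1}$$
In $\Omega$ the function $u$ is smooth, and differentiation gives
$$\mathcal LM=-D^2f-A^TM-MA+\delta M, \tag{6.2}$$
$$\partial_\nu M=-D^2w-MPM, \tag{6.3}$$
$$\mathcal Lw=Q:=\nu\cdot(Df+A^TDu-\delta Du)-\operatorname{tr}(MPM). \tag{6.4}$$
By Theorem 1, $Q$ and $q:=Q-\beta\cdot Dw$ are continuous across $\partial\Omega$. Let $Q_0=Q(x_0)=q(x_0)$.

We write $y(t)$ for solutions of $\dot y=-\nu(y)$. By (6.1), $w$ is nondecreasing along them.

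*Step 1: $w\in C^{1,1}$.* Let $x\in\Omega$, and let $v$ be the harmonic function in $B_{\rho(x)}(x)$ with boundary values $w$. Then
$$|w(z)-v(z)|\le C(\rho(x)^2-|z-x|^2).$$
At a point where the ball touches $\partial\Omega$, both $w$ and $Dw$ vanish. By Harnack's inequality, the inward radial slope of $v$ there is at least $c\,v(x)/\rho(x)$. Hence $v(x)\le C\rho(x)^2$, and so $w\le C\rho^2$.

Interior estimates for (6.2) give $|DM|+|Dq|\le C/\rho$. Schauder estimates then give $|D^2w|\le C$ in $\Omega$. Thus $w\in C^{1,1}$ and $\Delta w=q\,1_{\{w>0\}}$. By (6.3), $|\partial_\nu M|\le C$.

Let $x_k\to x_0$ with $x_k\in\Omega$. A subsequence of $w(x_k+\rho(x_k)z)/\rho(x_k)^2$ converges locally uniformly, and in $C^2$ near $z=0$. The limit is an entire nonnegative solution of $\Delta w_\infty=Q_01_{\{w_\infty>0\}}$. It has bounded Hessian, vanishes somewhere, and satisfies $\Delta w_\infty(0)=Q_0$.

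If $Q_0\le0$, the strong minimum principle gives $w_\infty\equiv0$, so $Q_0=0$. If $Q_0>0$, then $w_\infty$ is convex by (O1). In both cases
$$-o(1)I\le D^2w(x)\le(Q_0+o(1))I\qquad\text{as }x\to x_0\text{ in }\Omega. \tag{6.5}$$
The same argument at nearby points shows that $Q\ge0$ on $\partial\Omega$.

*Step 2: a comparison principle.* We claim the following.

(∗) If, near $x_0$, $v\in C(\overline\Omega)\cap C^2(\Omega)$ satisfies $\mathcal Lv\ge-C$ in $\Omega$ and $v\le0$ on $\partial\Omega$, then $v\le C'\phi$ in $\Omega$ near $x_0$.

Take $r$ small and $z\in\Omega\cap B_{r/2}(x_0)$. For large $a$, independent of $z$, and any $\Lambda\ge0$, the function $\Lambda\phi+a|x-z|^2-v$ is nonnegative on the boundary of $\Omega\cap B_r(x_0)$.

Suppose it has a negative interior minimum at $\bar x$. Let $e$ be a unit eigenvector of $M(\bar x)$ for $\phi(\bar x)$. The function $\Lambda u_{ee}+a|x-z|^2-v$ also has a minimum at $\bar x$. By (6.2),
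$$\mathcal Lu_{ee}(\bar x)\le-\kappa+C\phi(\bar x)\le-\kappa/2,$$
since $\phi(x_0)=0$ and $r$ is small. This is a contradiction for large $\Lambda$, independent of $z$. Evaluating at $x=z$ proves (∗).

*Step 3: $Q_0>0$.* Both $DP$ and $\mathcal LP$ are bounded. If $D^2H>0$, it follows that
$$\mathcal L\operatorname{tr}(MPM)\ge c|DM|^2-C|DM|-C\ge-C.$$
If $D^2H\equiv0$, this term vanishes. So $\mathcal LQ\le C$ in either case. By (∗) and (6.1),
$$Q\ge-C|Dw|. \tag{6.6}$$
Differentiate (6.4) along $\nu$. Using (6.1), (6.3) and $\operatorname{tr}(MPMPM)\ge0$, we get
$$\partial_\nu Q\ge\kappa|\nu|^2-C|Dw|-C|D^2w|. \tag{6.7}$$

The trajectory $y(t)$ from $x_0$ lies in $\Omega$ for small $t>0$. Otherwise $w$, and hence $M\nu$, would vanish along an initial arc. On that arc we would have $Du=p_0$ and $y(t)=x_0-t\nu(x_0)$, contrary to (2.6).

Suppose $Q_0=0$. Then (6.5) and (6.7) give $Q(y(t))\le-ct$ and $|Dw(y(t))|=o(t)$. This contradicts (6.6).

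*Step 4: $M$ is Hölder continuous.* By (6.5), $D^2w\le1.1\,Q_0I$ a.e. near $x_0$. Since $w\ge0$, this implies $|Dw|^2\le2.2\,Q_0w$ near $x_0$. Therefore
$$\mathcal Lw^{3/5}=\tfrac35w^{-2/5}\Big(Q-\tfrac25\frac{|Dw|^2}{w}\Big)\ge c\,w^{-2/5}. \tag{6.8}$$
By (∗), $\phi\ge cw^{3/5}\ge cw^{3/4}$. Along a trajectory starting in $\Omega$, (6.1) gives $\dot w\ge cw^{3/4}$. So $w(y(t))\ge ct^4$ and $\rho(y(t))\ge ct^2$.

Let $x,x'\in\Omega$ be at a small distance $r$, and follow both trajectories for time $t=r^{1/3}$. They remain within $Cr$ of each other. Since $|\partial_\nu M|\le C$ and $|DM|\le C/\rho$,
$$|M(x)-M(x')|\le Ct+Cr/t^2\le Cr^{1/3}.$$
Thus $M,q\in C^{1/3}(\overline\Omega)$ near $x_0$.

*Step 5: transversality.* Interior estimates now give $|DQ|\le C\rho^{-2/3}\le Cw^{-1/3}$. By (6.8), the functions $w^{3/5}\pm\partial_iw$ satisfy the hypotheses of (∗). Hence
$$|Dw|\le C\phi\le-C\,\nu\cdot Dw .$$
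So $w$ is nonincreasing in an open cone of directions around $\nu(x_0)$.

Consequently $\partial\Omega$ is a Lipschitz graph in that direction, and $\{w=0\}$ contains a truncated cone at $x_0$. Moreover, for trajectories starting in $\Omega$ and $0\le t\le t_0$,
$$\rho(y(t))\ge\rho(y(0))+ct. \tag{6.9}$$
Extend $q|_{\overline\Omega}$ to a Hölder function. By (O2), $\partial\Omega$ is $C^{1,\alpha}$ for some $\alpha\in(0,1/3]$. The cone property shows that $\nu$ points strictly out of $\Omega$.

*Step 6: higher regularity.* Suppose that $u\in C^{k+2,\alpha}(\overline\Omega)$ and $\partial\Omega\in C^{k+1,\alpha}$ near $x_0$. We know this for $k=0$.

The function $q$ is a smooth function of $(x,Du,M)$, so $q\in C^{k,\alpha}(\overline\Omega)$. Each $\partial_iw$ solves $\Delta\partial_iw=\partial_iq$ with zero boundary values. Boundary Schauder estimates [GT, Chs. 6 and 8] give $w\in C^{k+2,\alpha}(\overline\Omega)$.

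Interior estimates for (6.2) give $|D^jM|\le C_j\rho^{-(j-k-\alpha)_+}$. Hence, for $j\ge1$, any product of derivatives of $M$ of total order at most $k+j$ is $O(\rho^{\alpha-j})$. In particular $|D^{k+j}q|\le C\rho^{\alpha-j}$. Interior estimates for $D^{k+2}w$ then give $|D^{k+4}w|\le C\rho^{\alpha-2}$.

Differentiating (6.3) $k+2$ times now gives $|\partial_\nu D^{k+2}M|\le C\rho^{\alpha-2}$. Integrate along trajectories, using (6.9):
$$|D^{k+2}M|\le C+C\int_0^{t_0}(\rho+ct)^{\alpha-2}dt\le C\rho^{\alpha-1}.$$
In a Lipschitz domain this implies $u\in C^{k+3,\alpha}(\overline\Omega)$. So $q|_{\overline\Omega}$ has a $C^{k+1,\alpha}$ extension, and (O3) gives $\partial\Omega\in C^{k+2,\alpha}$.

This closes the induction. It applies at every nearby boundary point, so $\partial\Omega$ and $u|_{\overline\Omega}$ are smooth.

Finally, by transversality, $(z,t)\mapsto z+t\nu(z)$, with $z\in\partial\Omega$ and $t\ge0$, gives smooth local coordinates outside $\Omega$. In these coordinates $u=u(z)+t\,Du(z)\cdot\nu(z)$. So $u$ is smooth from that side too, and hence is $C^{2,1}$. It is not $C^3$, because $\Delta w$ jumps by $Q>0$. ∎

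## 7. Ergodic control and mean field games

Let $K$ be bounded and cone reducible. We prove Theorem 4.

### Existence and regularity

We use the vanishing discount method, as in [MRT, H1]. Let $u_\delta$ be the discounted value. By (3.2) and (5.1), the sets $T$ are bounded, and $D^2u_\delta$ is bounded on them, uniformly in $\delta\le1$. Letting $t\downarrow0$ in (3.1) gives $M(x)\le M(\pi(x))$, so the Hessian bound holds on all of $\mathbb R^d$.

Along a sequence $\delta\to0$, we therefore have $\delta u_\delta(0)\to\lambda$ and $\bar u_\delta:=u_\delta-u_\delta(0)\to u$ locally uniformly. The limit $u$ is convex, Lipschitz and $C^{1,1}$.

By Lemma 5.1, $\bar u_\delta$ is the value function for discount $1$ and running cost
$$f_\delta=f+(1-\delta)\bar u_\delta-\delta u_\delta(0).$$
Put $\tilde f=f+u-\lambda$. Then $|f_\delta-\tilde f|\le o(1)(1+|x|^2)$. For a fixed initial point, the optimal states of these discount-$1$ problems have uniformly bounded norm, so their values converge.

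Hence $u$ is the value function for discount $1$ and running cost $\tilde f$. This cost satisfies (H), so Theorems 1 and 2 apply, with
$$g=\mathcal Lu+f-\lambda.$$
Equations (2.3) and (6.2)–(6.4) hold with the original $f$ and $\delta=0$, so the proof of Theorem 3 also applies. The set $\overline\Omega$ is compact and $u(x)=u(\pi(x))+h(x-\pi(x))$. Thus $u$ solves (1.3).

Along the reflected process, (2.5) reads
$$u(X_t)-u(x)+\int_{[0,t]}\big((f(X_s)-\lambda)ds+h(d\xi_s)\big)=\sqrt2\int_0^tY_s\cdot dW_s. \tag{7.1}$$

### Uniqueness in part (a)

Let $(\lambda',v)$ be another solution. As a subsolution, $v$ is Lipschitz with $Dv\in K$ a.e. It also satisfies $\mathcal Lv+f\ge\lambda'$ in the viscosity sense, and hence in distributions [I]. Apply (2.5) to mollifications of $v$ and subtract (7.1):
$$E(v-u)(X^x_t)\ge(v-u)(x)+(\lambda'-\lambda)t. \tag{7.2}$$
Since $X^x$ is bounded, $\lambda'\le\lambda$.

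For $\tau\in(0,1)$, the growth condition shows that $v-\tau u$ has a global minimum at some $x_\tau$. Since $\tau Du\in\operatorname{int}K$, the supersolution inequality gives
$$\lambda'\ge\tau\lambda+\tau g(x_\tau)+(1-\tau)f(x_\tau).$$
Letting $\tau\uparrow1$ shows that $\lambda'=\lambda$. The same inequality then gives $f(x_\tau)\le\lambda$ and $g(x_\tau)\to0$. A limit point of $x_\tau$ lies in $\overline\Omega$ and is a global minimum point of $v-u$.

By (7.2) with $t=0$, the function $v-u$ also attains its global maximum at a point $x^*\in\overline\Omega$. By (7.2) again, $X^{x^*}$ stays in the set of maximum points.

This process enters $\Omega$ with positive probability. Otherwise $|Y|\ge c$, so the martingale in (7.1) would have quadratic variation at least $2c^2$ at time $1$. By (7.1) it is bounded below by a constant on $[0,1]$, which is impossible for such a time-changed Brownian motion.

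So $v-u$ attains its maximum in the connected set $\Omega$, where $\mathcal L(v-u)\ge0$. By the strong maximum principle it is constant on $\overline\Omega$. Its global maximum and minimum therefore agree. This proves (a).

### Part (b)

For an arbitrary control, (7.1) holds with $\ge$ and with $Y=Du(X)$. If the average cost is finite, then $t^{-1}\int_0^tE|X_s|^2ds$ is bounded for large $t$. So $Eu(X_t)/t\to0$ along a sequence, and the average cost is at least $\lambda$. The reflected process attains $\lambda$ by (7.1).

Since $X_t=x_{Y_t}$, Lemma 2.2 shows that the reflected process is Feller on the compact set $\overline\Omega$. It therefore has an invariant law.

Let $X'$ be the reflected process for a second cost $f'$ satisfying (H), driven by the same $W$. Put $\varepsilon=\sup_{\overline{\Omega'}}|Df-Df'|$. Monotonicity of the normal cone gives $(Y-Y')\cdot(d\xi-d\xi')\ge0$.

Apply the product rule to the bounded process $(X-X')\cdot(Y-Y')$. The terms containing $A$ cancel, and we obtain
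$$E\int_0^t(X-X')\cdot\big(Df(X)-Df'(X')\big)ds\le C.$$
Hence
$$\frac1t\,E\int_0^t|X-X'|^2ds\le\frac{\varepsilon^2}{\kappa^2}+\frac Ct.$$
Integrating over initial points shows that any invariant laws $m,m'$ of the two processes satisfy
$$W_1(m,m')\le\varepsilon/\kappa, \tag{7.3}$$
where $W_1$ is the Wasserstein distance. Taking $f'=f$ proves uniqueness of $m^*$.

### Part (c)

Let $(m,\mu)$ have finite cost. Then $m$ has a second moment. A cutoff extends (1.4) to all $\varphi\in C^2$ with bounded first and second derivatives. Taking $\varphi=u$, the cost of $(m,\mu)$ equals
$$\lambda+\int g\,dm+\int\!\!\int_0^1\big(h(e)-e\cdot Du(x-sre)\big)ds\,d\mu\ \ge\ \lambda. \tag{7.4}$$
For the stationary reflected process, let $\mu$ be the expected occupation measure of $(X_t,d\xi_t/d|\xi|_t,0)$ under $d|\xi|_t$ on $[0,1]$. By (2.5) and (7.1), the pair $(m^*,\mu)$ satisfies (1.4) and has cost $\lambda$.

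Now let $(m,\mu)$ be any minimiser. For $\psi\in C_c^\infty$ and small $\varepsilon$ of either sign, let $m_\varepsilon$ be the invariant law for the cost $f+\varepsilon\psi$. Adding the two optimality inequalities gives
$$\varepsilon\int\psi\,dm_\varepsilon\le\varepsilon\int\psi\,dm.$$
By (7.3), $m_\varepsilon\to m^*$. Hence $m=m^*$.

By (7.4), for $\mu$-a.e. $(x,e,r)$ we have $e\in N(Du(y))$ at every point $y$ of the segment $[x-re,x]$. At these points $e\cdot Du$ is maximal, so $M(y)e=0$.

Given $\varepsilon>0$, choose a smooth $\Psi$ with $|\Psi(p)-u(x_p)|\le\varepsilon$ on $K$. Choose a smooth $\chi$ with bounded derivative such that $\chi=0$ on $(-\infty,2\varepsilon]$ and $\chi'>0$ elsewhere. The function
$$\varphi=\chi\big(u-\Psi(Du)\big)$$
is $C^1$, has bounded gradient, and vanishes near $\overline\Omega\supset\operatorname{supp}m$. By mollification, the right side of (1.4) vanishes for this $\varphi$.

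On the segments above, $e\cdot D\varphi=\chi'\,h(e)\ge0$. So $\chi'$ vanishes there, which implies $h(y-\pi(y))\le3\varepsilon$. Letting $\varepsilon\to0$ shows that $\mu$-almost every segment lies in $\overline\Omega$.

The map $Du$ is constant on each such segment and injective on $\overline\Omega$. So $r=0$. Since $N(Du(x))\ne\{0\}$, also $x\in\partial\Omega$. This completes the proof of Theorem 4. ∎

### Mean field games

Let the running cost $f(x,m)$ depend on a probability measure $m$. As in [CS], call $m$ an *equilibrium* if it is the state law of an optimal relaxed stationary control for $f(\cdot,m)$.

**Corollary 7.1.** *Let $K$ be bounded and cone reducible. Suppose that $f(\cdot,m)$ satisfies (H) uniformly in $m$, that $D_xf(0,m)$ is bounded, and that $m\mapsto D_xf(\cdot,m)$ is continuous from weak convergence to locally uniform convergence.*

*Then an equilibrium exists. Every equilibrium is the invariant law of the strict reflecting control (1.2), which is long-run optimal from every initial state. The equilibrium is unique under the Lasry–Lions condition [LL]*
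$$\int\big(f(\cdot,m)-f(\cdot,m')\big)\,d(m-m')\ge0\qquad\text{for compactly supported }m,m'.$$

*Proof.* Let $\Phi(m)$ be the invariant law for $f(\cdot,m)$. By Theorem 4(c), the equilibria are exactly the fixed points of $\Phi$.

Normalise $f(0,m)=0$. The bound (5.1) on $\lambda$ and the identity $g=0$ on $\overline\Omega$ show that all the laws $\Phi(m)$ are supported in one ball. By (7.3), $\Phi$ is continuous. Schauder's theorem gives a fixed point.

Suppose $m\neq m'$ are equilibria. By Theorem 4(c), each equilibrium control is strictly suboptimal for the other's running cost. Adding the two strict inequalities contradicts the Lasry–Lions condition. ∎
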